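\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\G{{\mathbb G}}
\def\P{{\mathbb P}}
\def\H{{\rm H}}
\def\O{{\mathcal O}}
\def\sC{{\mathcal C}}
\def\sA{{\mathcal A}}
\def\sH{{\mathcal H}}
\def\Br{{\rm Br}}
\def\CH{{\rm CH}}
\def\Pic{{\rm Pic}}
\def\Hilb{{\rm Hilb}}
\def\Nrd{{\rm Nrd}}
\def\GL{{\rm GL}}
\def\SL{{\rm SL}}
\def\PGL{{\rm PGL}}
\def\s{{\rm s}}
\def\ab{{\rm ab}}
\def\red{{\rm red}}
\def\Fbar{\overline{\F}_p}

\title{Geometrically rational varieties that are not rational over a separably closed field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
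\noindent We show that over every imperfect separably closed field there is a smooth projective
variety which is geometrically rational but not retract rational. This answers a question of
Benoist and Wittenberg.
\end{abstract}

\section{Introduction}

Let $k$ be a field of characteristic $p>0$, and let $k_\s\subset\bar k$ be a separable closure and
an algebraic closure of $k$. Let $X$ be a smooth, projective, geometrically integral variety over
$k$ with a $k$-point. We write $A_0(X)\subset\CH_0(X)$ for the group of classes of zero-cycles of
degree zero. The {\em torsion order} of $X$ is the least positive integer, if there is one, that
annihilates $A_0(X_F)$ for all field extensions $F/k$, see \cite{CL17}. A rational variety is
stably rational, a stably rational variety is retract rational, and a retract rational $X$ has
torsion order 1, see \cite[Lemme 1.5]{CTP16}.

Coombes \cite{Co88} proved that a smooth projective surface which is rational over $\bar k$ is
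already rational over $k_\s$. This theorem is what allows one to study geometrically rational
surfaces over any field by Galois descent. Benoist and Wittenberg \cite[Thm.~B]{BW23} discovered
that purely inseparable extensions do affect rationality in dimension 3. For $\kappa$ algebraically
closed of characteristic 2, they gave a smooth intersection of two quadrics in $\P^5$ over
$\kappa((t))$ which has a rational point and is not rational, but becomes rational over
$\kappa((t^{1/2}))$. Such a threefold is also rational over the separable closure. They left open
whether a smooth projective variety over a separably closed field can be geometrically rational
without being rational, see item (v) of the remarks after \cite[4.14]{BW23}.

We prove that this happens over every imperfect separably closed field, in each dimension at least
$4p^2+3$, see Corollary \ref{sepclosed}. More precisely, for any power $q$ of $p$ we construct a
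smooth projective family $X\to\G_m$ over $\F_p$ with the following property. For any field $k$ of
characteristic $p$ and any $a\in k^\times$, the fibre $X_a$ is rational if $a$ is a $q$-th power,
and
$$\text{torsion order of } X_a\ =\ \text{order of } a \text{ in } k^\times/k^{\times q},$$
see Theorem \ref{main}. Thus $X_a$ is rational, or stably rational, or retract rational, exactly
when $a\in k^{\times q}$. In particular, the inseparable extension needed to reach rationality can
have arbitrarily large exponent. We know of no earlier example in odd characteristic of a smooth
projective variety with a rational point which is not rational but becomes so over the perfect
closure.

The proof starts from a surface $S$ with non-reduced Picard scheme. Such a surface can carry a
Brauer class which survives over $k_\s$ and dies over $\bar k$. This phenomenon goes back to
Grothendieck, see \cite[\S 5.2]{CTS21}, and the first of our two surfaces is modelled on that of
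Igusa \cite{Ig55}. We use the Brauer class to twist a constant family of rational varieties over
$S$. The twisted family has non-zero unramified cohomology in degree 3, for the same reason as in
the examples of Colliot-Th\'el\`ene and Ojanguren \cite{CTO89}. We then replace $S$ by a rational
base by taking Weil restrictions along ramified covers, a device also used in \cite{GHS03}. Here
one has to preserve both smoothness and the obstruction to rationality.

Resolution of singularities is not used. The two substantial results that we quote are the
description of the kernel of restriction to the function field of a torsor in degree 3 cohomology
\cite{GMS03}, and the pairing of zero-cycles with unramified cohomology of $p$-power torsion
\cite{KOY22}. Both are stated in Section \ref{degree3}.

The paper is arranged as follows. In Section \ref{weil} we give a smooth projective model of a Weil
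restriction along a double cover of curves, and we compare zero-cycles before and after Weil
restriction. The surfaces and their Brauer classes are constructed in Section \ref{brauer}, and the
twisted families in Section \ref{norm}. These three sections are combined in Section \ref{final} to
prove the main theorem.

\section{Weil restriction along double covers}\label{weil}

\subsection{A smooth projective model}

Let $T$ be a smooth variety over $\F_p$, and let $R\to T$ be the projectivisation of a vector
bundle of rank 2.

\begin{defi}
{\rm A morphism $\pi\colon\sC\to R$ is an {\em admissible double cover over $T$} if, \'etale
locally on $T$, it is isomorphic to $C\times T\to\P^1\times T$. Here $C\to\P^1$ is a separable
morphism of degree 2 over $\F_p$, the curve $C$ is smooth, projective and geometrically connected,
and $C$ is ordinary if $p=2$.}
\end{defi}

We write $R^\circ\subset R$ for the complement of the branch locus of $\pi$.

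\begin{prop}\label{model}
Let $\pi\colon\sC\to R$ be an admissible double cover over $T$. Let $V\to\sC$ be a smooth
projective morphism with geometrically connected fibres of dimension $d\geq1$. Then there is a
projective morphism $V^\sharp\to R$ with the following properties.

\smallskip

{\rm (i)} The restriction of $V^\sharp$ to $R^\circ$ is the Weil restriction of $V$ along the
\'etale cover $\pi^{-1}(R^\circ)\to R^\circ$.

{\rm (ii)} The morphism $V^\sharp\to T$ is smooth and projective, with geometrically connected
fibres of dimension $2d+1$.
\end{prop}
{\em Proof.} The scheme $H=\Hilb^2(V/T)$ is smooth and projective over $T$, of relative dimension
$2d+2$. Let $Z$ be a flat family of subschemes of length 2 of $V$. The Fitting ideal of the direct
image of $\O_Z$ on $\sC$ defines a relative divisor of degree 2. This gives a morphism
$H\to\Hilb^2(\sC/T)$. The fibres of $\pi$ give a morphism $R\to\Hilb^2(\sC/T)$. Put
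$$Y=H\times_{\Hilb^2(\sC/T)}R.$$
If $(Z,r)$ is a point of $Y$ with $r$ in $R^\circ$, then $Z$ maps isomorphically onto
$\pi^{-1}(r)$. Hence $Y$ satisfies (i), and it is smooth over $R^\circ$.

We now examine $Y$ at an $\Fbar$-point $(Z,r)$ such that $\pi^{-1}(r)=2c$. We extend scalars to
$\Fbar$, pass to the completed local ring $\Lambda$ of $T$, and identify $\sC_\Lambda$ with
$C_\Lambda$. Let $z$ be a local parameter of $C$ at $c$. Its norm $s$ is a local parameter of
$\P^1$ at $r$, and its trace is a power series $\phi(s)\in s\Fbar[[s]]$. Near $2c$, the universal
divisor of degree 2 has equation $z^2-\tau z+\nu=0$, and $R$ is given by $\tau=\phi(\nu)$. Thus,
formally at $Z$, the scheme $Y$ is the hypersurface in $H$ with equation
\begin{equation}
\tau=\phi(\nu),\label{hyp}
\end{equation}
where $\tau$ and $\nu$ are the trace and the norm of $z$ in the universal algebra of rank 2. There
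are three cases.

(a) {\em The scheme $Z$ consists of two distinct points.} The values $z'$, $z''$ of $z$ at these
points are part of a system of coordinates of $H$ over $\Lambda$. The equation (\ref{hyp}) reads
$z'+z''=\phi(z'z'')$, so $Y$ is smooth over $\Lambda$ at $(Z,r)$.

(b) {\em The scheme $Z$ is not reduced and is not contained in the fibre $V_c$.} Then $z$ generates
$\O_Z$, so $\tau$ and $\nu$ are part of a system of coordinates. Again $Y$ is smooth.

(c) {\em The scheme $Z$ is not reduced and is contained in $V_c$.} Choose coordinates
$z,u_1,\ldots,u_d$ of $V$ over $\Lambda$ in which $Z$ is given by $z=u_1^2=u_2=\ldots=u_d=0$. The
universal deformation of $Z$ is
$$u_1^2=\alpha u_1+\gamma,\qquad z=z_0+z_1u_1,\qquad u_i=v_i+w_iu_1\quad(2\leq i\leq d),$$
where $\alpha,\gamma,z_0,z_1,v_i,w_i$ are formal coordinates of $H$ over $\Lambda$. We have
$$\tau=2z_0+\alpha z_1,\qquad \nu=z_0^2+\alpha z_0z_1-\gamma z_1^2.$$
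If $p\neq2$, then (\ref{hyp}) has the linear term $2z_0$. So for odd $p$ the scheme $Y$ is smooth
over $T$, and we put $V^\sharp=Y$.

Let $p=2$. The exponent of the different of $C\to\P^1$ at $c$ is $2m_c$, where $m_c$ is the order
of $\phi$. The genus of $C$ is $\sum_c m_c-1$, and its 2-rank is $\sum_c1-1$ by the
Deuring--Shafarevich formula \cite[\S1]{Cr84}. Since $C$ is ordinary, all $m_c$ are equal to 1.
Thus $\phi(s)=\lambda s+\ldots$ with $\lambda\neq0$. Let $I=(\alpha,z_0,z_1)$. In case (c), the
equation (\ref{hyp}) is congruent modulo $I^3$ to
$$\alpha z_1+\lambda z_0^2+\lambda\gamma z_1^2=0.$$
For every value of $\gamma$ this is a smooth conic in the variables $(\alpha:z_0:z_1)$. Hence the
exceptional divisor of the blow-up of $I$ in $Y$ is a smooth conic bundle over the zero locus of
$I$. It is a Cartier divisor, and (\ref{hyp}) has coefficients in $\Fbar$, so the blow-up is smooth
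over $\Lambda$. It follows that $I$ is the ideal of the reduced non-smooth locus $\Sigma$ of
$Y\to T$. We let $V^\sharp$ be the blow-up of $\Sigma$ in $Y$. It is smooth over $T$ and still
satisfies (i).

In all cases, each geometric fibre of $V^\sharp\to T$ has pure dimension $2d+1$. The fibre of $Y$
over a branch point is the union of $\Hilb^2(V_c)$ and the variety of sections of $V$ over $2c$.
Both have dimension $2d$, and so does the exceptional divisor when $p=2$. Therefore the part of a
geometric fibre of $V^\sharp\to T$ that lies over $R^\circ$ is dense. This part is irreducible by
(i). \hfill$\Box$

\subsection{Zero-cycles}

Let $f\colon V\to B$ be a morphism of smooth projective varieties over a field $k$, not necessarily
connected. We denote by $e(V/B)\geq0$ the generator of the ideal of integers that annihilate
$${\rm Ker}\big(f_*\colon\CH_0(V_F)\to\CH_0(B_F)\big)$$
for all field extensions $F/k$. When $B={\rm Spec}(k)$ and $V$ is geometrically integral with a
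$k$-point, this is the torsion order of $V$ whenever the latter exists.

\begin{lem}\label{transfer}
Let $f\colon V\to B$ be a smooth morphism of smooth projective $k$-varieties which has a section
$\sigma$ over a dense open subset of $B$. Let $\pi\colon B\to B'$ be a finite, flat, generically
\'etale morphism onto a smooth, projective, connected $k$-variety. Let $f'\colon V'\to B'$ be a
morphism from a smooth projective $k$-variety which, over a dense open subset of $B'$, is the Weil
restriction of $V$ along $\pi$. Then $f'$ has a rational section, and $e(V/B)$ divides $e(V'/B')$.
\end{lem}
{\em Proof.} Choose a dense open subset $U'\subset B'$ over which $\pi$ is \'etale and $V'$ is the
Weil restriction, and such that $\sigma$ is defined on $U=\pi^{-1}(U')$. Then $\sigma$ induces a
section of $f'$ over $U'$.

The tautological morphism $V'_{U'}\times_{U'}U\to V$ is a finite correspondence from $V'_{U'}$ to
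$V$. Its closure in $V'\times V$ induces maps $\Gamma_*\colon\CH_0(V'_F)\to\CH_0(V_F)$. In the same
way, the closure of the graph of $\sigma$ induces maps $\sigma_*\colon\CH_0(B_F)\to\CH_0(V_F)$.

Let $v\in V_U(F)$ and $b=f(v)$. The \'etale $F$-scheme $\pi^{-1}(\pi(b))$ is a disjoint union
$\{b\}\sqcup Q$. An $F$-point of $V'$ above $\pi(b)$ is the same as a section of $f$ over this
scheme. Let $x$ be the section equal to $v$ at $b$ and to $\sigma$ on $Q$. Let $x_0$ be the section
equal to $\sigma$ everywhere. Then
$$f'_*([x]-[x_0])=0,\qquad \Gamma_*([x]-[x_0])=[v]-[\sigma(b)].$$
Hence $e'=e(V'/B')$ annihilates $[v]-[\sigma(b)]$.

We apply this over the residue fields of closed points and push forward. We obtain
$e'(z-\sigma_*f_*z)=0$ in $\CH_0(V_F)$ for every zero-cycle $z$ supported on $(V_U)_F$. Since $V$
is smooth and $V_U$ is dense, every class in $\CH_0(V_F)$ has such a representative. Thus $e'$
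annihilates the kernel of $f_*$. \hfill$\Box$

\section{Brauer classes killed by inseparable extensions}\label{brauer}

From now on we fix $q=p^n$ with $n\geq1$. For a character $\chi$ with values in $\Z/q$ and a unit
$a$, we write $(\chi,a)$ for the associated cyclic algebra of degree $q$, and also for its Brauer
class.

\subsection{Characters of torsion type}

\begin{defi}
{\rm Let $S$ be a smooth, projective, connected variety over $\Fbar$. A character
$\chi\in\H^1(S,\Z/q)$ is {\em of torsion type} if it takes the value 1 on an element of finite
order of $\pi_1(S)^\ab$.}
\end{defi}

\begin{prop}\label{inject}
If $\chi$ is of torsion type, then for any field $k$ containing $\Fbar$ the map
$$k^\times/k^{\times q}\to\Br(k(S)),\qquad a\mapsto(\chi,a),$$
is injective.
\end{prop}
{\em Proof.} An element of order $p$ of $k^\times/k^{\times q}$ has the form $b^{q/p}$ with
$b\notin k^p$. We have $(\chi,b^{q/p})=(\chi\bmod p,\,b)$, and $\chi\bmod p$ is of torsion type. So
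we can assume that $q=p$, and we must show that $(\chi,b)\neq0$.

Let $\tilde S\to S$ be the cyclic \'etale cover defined by $\chi$, with automorphism $\delta$ of
order $p$. Suppose that $(\chi,b)=0$. Then $b$ is the norm of some $u\in k(\tilde S)^\times$. The
divisor of $u$ has norm zero. The divisors on $\tilde S_k$ form a permutation module, so
${\rm div}(u)=D-\delta D$ for some divisor $D$. The map $g\mapsto u\,\delta(g)$ is then a
$\delta$-semilinear automorphism $\varphi$ of the line bundle $M=\O(-D)$, and $\varphi^p=b$.

Let $A$ be a $k$-algebra. If $\alpha\in A$ satisfies $\alpha^p=b$, then $\alpha^{-1}\varphi$ is a
descent datum on $M_A$. It defines a line bundle $M_\alpha$ on $S_A$. Similarly, for
$\zeta\in\mu_p(A)$ the descent datum $\zeta^{-1}\delta$ on the structure sheaf defines a line
bundle $L_\zeta$ on $S_A$. We have
\begin{equation}
M_{\alpha\zeta}\cong M_\alpha\otimes L_\zeta.\label{twist}
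\end{equation}
Let $P=\Pic_{S/\Fbar}$. Recall the isomorphisms
\begin{equation}
\H^1(S,\Z/p^m)\cong{\rm Hom}(\mu_{p^m},P),\label{cartier}
\end{equation}
under which reduction modulo $p$ corresponds to restriction to $\mu_p$, see
\cite[Ch.~III, Prop.~4.16]{Mi80}. Up to sign, $\chi$ corresponds to the homomorphism
$\iota\colon\zeta\mapsto L_\zeta$.

Now $k'=k[\alpha]/(\alpha^p-b)$ is a field, so $M_\alpha\in P(k')$ lies in $P_\red(k')$. Here
$P_\red$ is a subgroup scheme of $P$, because $\Fbar$ is perfect. Take
$A=k'[\zeta]/(\zeta^p-1)$. The two $k$-algebra maps $k'\to A$ sending $\alpha$ to $\alpha$ and to
$\alpha\zeta$ show that $M_\alpha$ and $M_{\alpha\zeta}$ both lie in $P_\red(A)$. By (\ref{twist}),
so does $L_\zeta$. Hence $\iota$ factors through the abelian variety $P^0_\red$.

The multiplicative part of the $p$-divisible group of an abelian variety over $\Fbar$ is a power of
$\mu_{p^\infty}$. Therefore $\iota$ extends to $\mu_{p^m}$ for every $m$. By (\ref{cartier}), the
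character $\chi$ lifts to $\Z/p^m$ for every $m$. An element on which $\chi$ takes the value 1 is
sent by such a lifting to an element of order $p^m$, so it has infinite order. This contradicts the
assumption on $\chi$. \hfill$\Box$

\subsection{Two surfaces}

We need a character of torsion type on a surface which is built from double covers and \'etale
covers.

\begin{prop}\label{surface}
There exist smooth projective varieties over $\F_p$ and morphisms
$$S\longrightarrow B_1\longrightarrow R_1\longrightarrow B_2\longrightarrow\P^1,$$
and a character $\chi\in\H^1(S,\Z/q)$, with the following properties.

\smallskip

{\rm (i)} $B_2\to\P^1$ is an admissible double cover over $\F_p$.

{\rm (ii)} $B_1\to R_1$ is an admissible double cover over $B_2$.

{\rm (iii)} $S\to B_1$ is a finite \'etale cover.

{\rm (iv)} $\chi$ is of torsion type on some connected component of $S\times\Fbar$.

\smallskip

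\noindent If $q=p$, one can take $S=B_1$.
\end{prop}
{\em Proof.} {\em The case $q=p$.} Let $\tilde D$ be the smooth projective curve over $\F_p$ given
by
$$y_1^p-y_1=x,\qquad y_2^p-y_2=x^{-1}.$$
It is a geometrically connected Galois cover of the $x$-line with group $G=\F_p^2$. The non-trivial
inertia groups are the two coordinate axes of $G$. Thus $G_0=\{(i,-i)\}$ acts freely on $\tilde D$.
The quotient $D=\tilde D/G_0$ is the curve
$$y^p-y=x+x^{-1},\qquad y=y_1+y_2.$$
Its genus and its $p$-rank are both $p-1$. The function $y$ gives a separable double cover
$D\to\P^1$, which is equivariant for the automorphism $\delta\colon y\mapsto y+1$.

Let $E$ be an elliptic curve over $\F_p$ with a rational point $\varepsilon$ of order $p$. There is
one with exactly $p$ rational points, by \cite[Thm.~4.1]{Wa69}. Let $(i,j)\in G$ act on $E$ by
translation by $(i+j)\varepsilon$. Then $G$ acts freely on $E\times\tilde D$. Put
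$$S=B_1=(E\times\tilde D)/G=(E\times D)/\F_p,\qquad R_1=(E\times\P^1)/\F_p,\qquad
B_2=E/\langle\varepsilon\rangle.$$
The action of $\F_p$ on $\P^1$ lifts to a linear action, so $R_1$ is the projectivisation of a
vector bundle on $B_2$. The elliptic curve $B_2$ is ordinary, and is a separable double cover of
$\P^1$. This gives (i), (ii) and (iii).

Let $\chi$ be the composition of $\pi_1(S)\to G$ with the first projection $G\to\F_p$. To check
(iv) we work over $\Fbar$. For $e\in E$, let $i_e\colon D\to S$ be the map induced by the inclusion
of $\{e\}\times D$. The character $i_e^*\chi$ defines the connected cover $\tilde D\to D$, so it is
surjective. All the $i_e$ induce the same map $i_*\colon\pi_1(D)^\ab\to\pi_1(S)^\ab$. Since
$i_e\circ\delta=i_{e-\varepsilon}$, we have $i_*\delta_*=i_*$. As $D/\langle\delta\rangle=\P^1$,
the endomorphism $1+\delta+\ldots+\delta^{p-1}$ vanishes on the Jacobian of $D$, hence on
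$\pi_1(D)^\ab$. Thus $p\,i_*=0$, which proves (iv).

\smallskip

{\em The general case.} Let $C$ be the curve $D$ if $p$ is odd, and the curve
$y^2+y=x+x^{-1}+(x+1)^{-1}$ if $p=2$. It is an ordinary curve of genus at least 2 over $\F_p$, and
a separable double cover of $\P^1$. Put $B_1=C\times C$, $R_1=\P^1\times C$ and $B_2=C$.

Let $\Pi=\pi_1(C\times\Fbar)$. By a theorem of Shafarevich, the maximal pro-$p$ quotient of $\Pi$
is free of rank equal to the $p$-rank of $C$, see \cite[\S1]{Cr84}. Hence there is a surjection
$\rho$ from $\Pi$ onto the group of upper unitriangular $3\times3$ matrices over $\Z/q$. Choose
$g_1,g_2\in\Pi$ mapping to the two standard generators. The centre of this matrix group is
generated by $\rho([g_1,g_2])$, and we use this generator to identify the centre with $\Z/q$. Let
$N\subset\Pi$ be the inverse image of the centre. Consider the open subgroup
$$\Pi'=\{(g,h)\in\Pi\times\Pi\ :\ gh^{-1}\in N\}$$
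of $\Pi\times\Pi=\pi_1(B_1\times\Fbar)$. The formula $\chi(g,h)=\rho(gh^{-1})$ defines a
homomorphism $\Pi'\to\Z/q$ which takes the value 1 on $\omega=([g_1,g_2],1)$.

We claim that $\omega$ has finite order in $\Pi'^{\,\ab}$. For $h\in N$ and $g\in\Pi$ we have
$([h,g],1)=[(h,1),(g,g)]$. So $[N,\Pi]\times1$ lies in the commutator subgroup of $\Pi'$. Modulo
$[N,\Pi]$, the elements $[g_1,g_2]$ and $g_1^q$ of $N$ are central. Hence
$[g_1,g_2]^q\equiv[g_1^q,g_2]\equiv1$, which proves the claim.

The cover of $B_1\times\Fbar$ defined by $\Pi'$ and the character $\chi$ both descend to a finite
field. Let $S$ be the descended cover, considered as a scheme over $\F_p$. It is finite and \'etale
over $B_1$, and it satisfies (iv). \hfill$\Box$

\section{Reduced norm fibrations}\label{norm}

\subsection{A smooth projective model}

\begin{lem}\label{compact}
There is a smooth projective $\GL_q\times\GL_q$-equivariant compactification $\overline{\GL}_q$ of
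$\GL_q$ over $\F_p$ on which the determinant extends to a morphism
$\det\colon\overline{\GL}_q\to\P^1$. This morphism is smooth over $\G_m$.
\end{lem}
{\em Proof.} Kausz \cite{Ka00} constructed, over $\Z$, a smooth projective equivariant
compactification of $\GL_q$ whose boundary is a normal crossing divisor with smooth components.
Blowing up the intersection of two boundary components preserves these properties. Call two
components a bad pair if they meet, and $\det$ has a zero along one and a pole along the other. If
there is no bad pair, then $\det$ is a morphism.

Otherwise, let $m$ be the largest absolute value of the order of $\det$ along a member of a bad
pair. Blow up the intersection of a bad pair in which $m$ or $-m$ occurs, choosing a pair with
orders $(m,-m)$ if there is one. The order along the exceptional divisor is the sum of the two
orders. Any other component which meets the exceptional divisor met both members of the pair. It
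follows that every new bad pair has both orders of absolute value less than $m$. So the number of
bad pairs in which $\pm m$ occurs has decreased, and the process terminates.

Finally, multiplication by ${\rm diag}(u,1,\ldots,1)$ identifies $\det^{-1}(\G_m)$ with
$\G_m\times\det^{-1}(1)$. Since the former is smooth, so is $\det^{-1}(1)$. This gives the last
statement. \hfill$\Box$

\medskip

Fix a monic irreducible quadratic polynomial $h(t)\in\F_p[t]$, and put
$$f(t)=\frac{t(t-1)}{h(t)}=\frac{(t-\xi_1)(t-\xi_2)}{(t-\xi_3)(t-\xi_4)},$$
where $\xi_1,\ldots,\xi_4\in\Fbar$ are distinct. Define
$$V_0=\{(x,t)\in\overline{\GL}_q\times\P^1\ :\ \det(x)=f(t)\}.$$
This projective variety is smooth, because $\det$ is smooth over $\G_m$ and $f$ is \'etale over $0$
and $\infty$. It is finite and flat over $\overline{\GL}_q$, so the open subset where $x\in\GL_q$
is dense. This subset is the product of $\SL_q$ and an open subset of $\P^1$. Hence $V_0$ is
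geometrically integral and rational, of dimension $q^2$. The group $\PGL_q$ acts on $V_0$ by
conjugation on $x$, and fixes the point $(x,t)=(1,\infty)$.

Let $S$ and $\chi$ be as in Proposition \ref{surface}. Let $\sA$ be the Azumaya algebra $(\chi,a)$
on $S\times\G_m$, where $a$ is the coordinate on $\G_m$. We twist $V_0$ by the $\PGL_q$-torsor
attached to $\sA$. Some ample line bundle on $V_0$ is $\PGL_q$-linearised, so the result is a
smooth projective morphism
$$V\to S\times\G_m.$$
The fixed point gives a section $\sigma$, and $t$ gives a morphism $V\to\P^1$. A fibrewise dense
open subset of $V$ is given by the equation
\begin{equation}
\Nrd_\sA(x)=f(t)\neq0.\label{nrd}
\end{equation}
For a field $k$ of characteristic $p$ and $a\in k^\times$, we write $V_a\to S_k$ for the fibre over
$a$. If $a\in k^{\times q}$, then $\sA$ is split at the generic points of $S_k$. In this case the
generic fibres of $V_a\to S_k$ are rational.

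\subsection{Unramified cohomology in degree 3}\label{degree3}

For a field $F$ of characteristic $p$ we write
$$\H^3(F)=\H^1(F,K_2(F_\s)/q)=\H^1(F,W_n\Omega^2_{\log}).$$
The second equality is the theorem of Bloch, Gabber and Kato \cite[\S2]{BK86}. This group is the
$q$-torsion subgroup of $\H^3(F,\Q/\Z(2))$, see \cite[Part~2, App.~A]{GMS03}. Likewise,
$\H^1(F,F_\s^\times/q)=\Br(F)[q]$.

Let $\sH$ be the Zariski sheaf on smooth $k$-varieties associated with
$U\mapsto\H^1_{\text{\'et}}(U,W_n\Omega^2_{\log})$. If $\chi\in\H^1(U,\Z/q)$ and $a,g$ are units on
$U$, then the cup product $\chi\cup\{a,g\}$ defines an element of $\sH(U)$. We use the following
three results.

\smallskip

(A) If $U$ is smooth and connected, then $\sH(U)\to\H^3(k(U))$ is injective. This is part of the
Gersten property proved by Gros--Suwa and Shiho, see \cite[Remark 1.5\,(4)]{KOY22}.

\smallskip

(B) Let $Y$ be a smooth projective $k$-variety, let $\theta\in\sH(Y)$, and let $F$ be the function
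field of a smooth $k$-variety. Then there is a homomorphism $\CH_0(Y_F)\to\H^3(F)$ sending the
class of each $y\in Y(F)$ to $y^*\theta$. See Prop.~1.3, Thm.~3.5 and the proof of Thm.~3.2 in
\cite{KOY22}.

\smallskip

(C) Let $Y$ be a torsor under an absolutely simple, simply connected group over a field $F$ of any
characteristic. Then the kernel of $\H^3(F,\Q/\Z(2))\to\H^3(F(Y),\Q/\Z(2))$ is cyclic, generated by
the Rost invariant of $Y$, see \cite[Part~2, Thm.~9.10]{GMS03}.

\begin{lem}\label{residue}
Let $K$ be a field of characteristic $p$. Let $\chi\in\H^1(K,\Z/q)$, $a\in K^\times$ and
$g\in K(t)^\times$. If $\chi\cup\{a,g\}=0$ in $\H^3(K(t))$, then
${\rm ord}_\xi(g)\cdot(\chi,a)=0$ in $\Br(K)$ for all $\xi\in K$.
\end{lem}
{\em Proof.} The class $\chi\cup\{a,g\}$ is inflated from $\H^1(K,K_2(K_\s(t))/q)$. By
\cite[\S2]{BK86}, the group $K_2(K_\s(t))/q$ is the group of invariants of $K_2(K(t)_\s)/q$ under
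the absolute Galois group of $K_\s(t)$. So this inflation map is injective. The tame symbol at
$t=\xi$ sends our class to $\pm{\rm ord}_\xi(g)\cdot(\chi,a)$ in $\H^1(K,K_\s^\times/q)$.
\hfill$\Box$

\begin{prop}\label{lower}
Let $k$ be a separably closed field of characteristic $p$, and let $a\in k^\times$. Then the order
$r$ of $a$ in $k^\times/k^{\times q}$ divides $e(V_a/S_k)$.
\end{prop}
{\em Proof.} We can replace $S_k$ by a connected component on which $\chi$ is of torsion type, and
$V_a$ by the inverse image of this component. Let $K=k(S)$ and $F=k(V_a)$. By Proposition
\ref{inject}, the class $(\chi,a)\in\Br(K)$ has order $r$. Put
$$g_3=\frac{t-\xi_1}{t-\xi_3},\qquad g_4=\frac{t-\xi_1}{t-\xi_4},\qquad
\theta_j=\chi\cup\{a,g_j\}\in\H^3(K(t)).$$
Both classes are annihilated by $r$. Lemma \ref{residue}, applied at $\xi_3$ and at $\xi_4$, shows
that they generate a subgroup $\Theta\cong(\Z/r)^2$.

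By (\ref{nrd}), the field $F$ is the function field of a torsor under $\SL_1(\sA)$ over $K(t)$. By
(C), the kernel of $\Theta\to\H^3(F)$ is cyclic. The quotient of $(\Z/r)^2$ by a cyclic subgroup
has exponent $r$. Hence the image of $\Theta$ in $\H^3(F)$ contains an element $\theta$ of order
$r$.

Let us show that the images of $\theta_3$ and $\theta_4$ belong to $\sH(V_a)$. The generic solution
$x\in\sA_F$ of (\ref{nrd}) has a separable reduced characteristic polynomial, since $V_0$ dominates
$\GL_q$. Thus $L=F[x]$ is an \'etale algebra of degree $q$ which splits $\sA_F$, and
$N_{L/F}(x)=f(t)$. The projection formula gives
$$\chi\cup\{a,f(t)\}={\rm cores}_{L/F}(\chi\cup\{a,x\})=0\quad\text{in }\H^3(F).$$
So in $\H^3(F)$ we have
$$\theta_3=\chi\cup\{a,g_3\}=\chi\cup\{a,g_3/f\}.$$
The function $g_3$ is a unit on the open subset of $V_a$ where $t\neq\xi_1,\xi_3$. The function
$g_3/f$ is a unit on the open subset where $t\neq\xi_2,\xi_4$. These two subsets cover $V_a$, and
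by (A) the two classes glue to an element of $\sH(V_a)$. The same argument applies to $\theta_4$.

The section $\sigma$ is contained in the locus $t=\infty$, where $g_3=g_4=1$. Therefore
$\theta\in\sH(V_a)$ and $\sigma^*\theta=0$.

Let $\eta\in V_a(F)$ be the generic point. Let $\eta_0\in V_a(F)$ be the value of $\sigma$ at the
image of $\eta$ in $S$. The class $[\eta]-[\eta_0]$ lies in the kernel of
$\CH_0((V_a)_F)\to\CH_0(S_F)$. The homomorphism in (B) sends it to
$\eta^*\theta-\eta_0^*\theta=\theta$, which has order $r$. Hence $r$ divides $e(V_a/S_k)$.
\hfill$\Box$

\section{Rationality and $q$-th powers}\label{final}

We can now prove our main result.

\begin{theo}\label{main}
Let $q>1$ be a power of a prime $p$. There is a smooth projective morphism $X\to\G_m$ over $\F_p$,
with geometrically integral fibres, such that for every field $k$ of characteristic $p$ and every
$a\in k^\times$ the following statements hold.

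\smallskip

{\rm (i)} The fibre $X_a$ has a $k$-point. If $a\in k^{\times q}$, then $X_a$ is rational over $k$.

{\rm (ii)} The torsion order of $X_a$ is equal to the order of $a$ in $k^\times/k^{\times q}$.

\smallskip

\noindent If $q=p$, the fibres can be taken of dimension $4p^2+3$.
\end{theo}
{\em Proof.} We use the varieties of Proposition \ref{surface} and the morphism $V\to S\times\G_m$
of Section \ref{norm}. Let
$$V_1\to B_1\times\G_m$$
be the Weil restriction of $V$ along the finite \'etale cover $S\times\G_m\to B_1\times\G_m$. It is
smooth and projective, with geometrically connected fibres. Proposition \ref{model}, applied with
$T=B_2\times\G_m$, gives
$$V_2=V_1^\sharp\to R_1\times\G_m\to B_2\times\G_m,$$
where the composition is smooth and projective with geometrically connected fibres. A second
application, with $T=\G_m$, gives
$$X=V_2^\sharp\to\P^1\times\G_m\to\G_m,$$
where again the composition is smooth and projective with geometrically connected fibres. If $q=p$
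and $S=B_1$, the relative dimension is $2(2p^2+1)+1=4p^2+3$.

Weil restriction commutes with base change. So each of the morphisms
$$V_{1,a}\to B_{1,k},\qquad V_{2,a}\to R_{1,k},\qquad X_a\to\P^1_k$$
is, over a dense open subset of its base, the Weil restriction of $V_a\to S_k$, of
$V_{1,a}\to B_{1,k}$ and of $V_{2,a}\to B_{2,k}$, respectively.

(i) The section $\sigma$ induces a section of $V_{1,a}\to B_{1,k}$, hence a rational section of
$V_{2,a}\to R_{1,k}$. The generic fibre of $R_{1,k}\to B_{2,k}$ is a projective line, and $V_{2,a}$
is proper. So $V_{2,a}\to B_{2,k}$ has a rational section. This induces a section of
$X_a\to\P^1_k$, so $X_a(k)\neq\emptyset$.

Let $a\in k^{\times q}$. Then the generic fibres of $V_a\to S_k$ are rational. The Weil restriction
of a rational variety along a finite separable extension is rational. Hence the generic fibres of
$V_{1,a}\to B_{1,k}$ and $V_{2,a}\to R_{1,k}$ are rational, and so is that of $V_{2,a}\to B_{2,k}$.
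Therefore the generic fibre of $X_a\to\P^1_k$ is rational, and $X_a$ is rational over $k$.

(ii) Let $r$ be the order of $a$ in $k^\times/k^{\times q}$. Then $a=b^{q/r}$ for some
$b\in k^\times$. For any field $F$ containing $k$, the degree of $F'=F(b^{1/r})$ over $F$ divides
$r$. By (i), the variety $(X_a)_{F'}$ is rational, so $A_0((X_a)_{F'})=0$. By restriction and
corestriction, $r$ annihilates $A_0((X_a)_F)$. Thus the torsion order of $X_a$ divides $r$.

For the converse we can assume that $k$ is separably closed. Indeed, passing to $k_\s$ does not
change $r$, and it replaces the torsion order by a divisor. The Chow groups of zero-cycles of a
projective bundle and of its base are the same, so
$$e(V_{2,a}/R_{1,k})=e(V_{2,a}/B_{2,k}),\qquad e(X_a/\P^1_k)=e(X_a/k).$$
Proposition \ref{lower} and three applications of Lemma \ref{transfer} now give
$$r\ \mid\ e(V_a/S_k)\ \mid\ e(V_{1,a}/B_{1,k})\ \mid\ e(V_{2,a}/B_{2,k})\ \mid\ e(X_a/k).$$
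The last integer is the torsion order of $X_a$. \hfill$\Box$

\begin{cor}\label{criterion}
In the notation of Theorem \ref{main}, the following properties are equivalent: $X_a$ is rational;
$X_a$ is stably rational; $X_a$ is retract rational; $X_a$ has torsion order $1$;
$a\in k^{\times q}$.
\end{cor}
{\em Proof.} Each of the first three properties implies the next one, as recalled in the
introduction. The fourth implies the fifth by Theorem \ref{main} (ii), and the fifth implies the
first by Theorem \ref{main} (i). \hfill$\Box$

\begin{cor}\label{sepclosed}
Let $k$ be an imperfect field of characteristic $p$, for example an imperfect separably closed
field.

\smallskip

{\rm (i)} For every $d\geq4p^2+3$ there is a smooth, projective, geometrically integral $k$-variety
of dimension $d$ with a $k$-point which is rational over a purely inseparable extension of $k$ of
degree $p$, but is not retract rational over any separable extension of $k$.

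{\rm (ii)} For every $n\geq1$ there is a smooth, projective, geometrically integral $k$-variety
with a $k$-point which is rational over $k^{1/p^n}$, but is not retract rational over
$k_\s^{1/p^{n-1}}$.
\end{cor}
{\em Proof.} Choose $a\in k\setminus k^p$. It is not a $p$-th power in any separable extension of
$k$. For (i), take $q=p$ and the product of $X_a$ with a projective space. For (ii), take $q=p^n$
and the variety $X_a$. \hfill$\Box$

\begin{rem}
{\rm All geometric fibres of $X\to\G_m$ are rational. Nevertheless, by Corollary \ref{criterion},
there is no smooth morphism $T\to\G_m$, with $T$ integral, for which the generic fibre of $X_T\to T$
is retract rational.}
\end{rem}

\begin{rem}
{\rm The bound $4p^2+3$ comes from the construction, and we have no reason to think that it is
optimal. In particular, we do not know whether the theorem of Coombes holds for threefolds.}
\end{rem}

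\end{document}
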